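\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\bqq{{\bar\QQ}}
\def\g{\gamma}
\def\p{{\mathfrak p}}
\def\vo{\operatorname{vol}}

\begin{document}
\title{\bf Volumes of hyperbolic manifolds, $K$-theory\\ and finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper $n=2m-1\ge 3$. Hyperbolic manifolds are connected, oriented, complete and of finite volume. The homology of a matrix group is that of the underlying discrete group.

\vskip 3mm\noindent
{\bf 1. The $K$-theory class of a hyperbolic manifold}.
Let $r:K_n(\CC)\to\RR$ be the Borel regulator, normalized as in [G1], and write $K_n(F)_\QQ=K_n(F)\otimes\QQ$.

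\begin{theorem}[Goncharov {[G1]}]\label{gon}
A hyperbolic $n$-manifold $M$ has a natural invariant $\g(M)\in K_n(\bqq)_\QQ$ with $r(\g(M))=\vo(M)$.
\end{theorem}

The class is built from the holonomy representation, and the theorem describes one of its regulators. We extend it in two ways, in every odd dimension. First, the hyperbolic structure is not needed: the class $\g(M)$ is carried by a flat bundle on any space which maps to $M$ with degree one {\it at the level of finite quotients}. Second, the volume bounds the regulators of all Galois conjugates of $\g(M)$.

\vskip 3mm\noindent
{\bf 2. Cycles and profinite maps}.
A {\it cycle} is a finite connected complex $X$ with a subcomplex $Y$, possibly empty, and a class $z\in H_n(X,Y;\ZZ)$. Put $\pi=\pi_1X$. Join the components of $Y$ to the base point and let $\pi_i\subset\pi$ be the images of their fundamental groups. If all cusps of a hyperbolic manifold $M$ are tori, we regard its compact core, with its boundary and fundamental class, as a cycle. This includes closed manifolds, and every hyperbolic manifold has such a finite cover.

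Let $G$ be the split group $SO_{2m}$ and $U$ the unipotent radical of the stabilizer of an isotropic line. A {\it representation} of a cycle over a ring $A$ is a homomorphism $\rho:\pi\to G(A)$ together with elements $g_i\in G(A)$ such that $g_i^{-1}\rho(\pi_i)g_i\subset U(A)$. It gives a class
$$
\rho_*z\in H_n(G(A),U(A);\ZZ).
$$
For $A=\bqq$ Goncharov's construction turns this class into an element $\g(\rho,z)\in K_n(\bqq)_\QQ$, see s.~2.1. For the holonomy of $M$ it is $\g(M)$. Let $\Xi(X)$ be the set of all the elements $\g(\rho,z)$. It is finite (s.~2.3).

Let $X'$ be a second cycle, and $\hat\pi'$ the profinite completion of its fundamental group. A {\it profinite map} $X\to X'$ is a homomorphism $\varphi:\pi\to\hat\pi'$ together with indices $a(i)$ and elements $u_i\in\hat\pi'$ such that $u_i^{-1}\varphi(\pi_i)u_i$ lies in the closure of $\pi'_{a(i)}$. If $\Delta$ is a finite quotient of $\pi'$ and $\Delta_a$ is the image of $\pi'_a$, then both $z$ and $z'$ have images in
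\begin{equation}\label{fin}
H_n\Bigl(B\Delta,\coprod_aB\Delta_a;\ZZ/\ell^k\Bigr).
\end{equation}
We say that $\varphi$ has {\it $\ell$-adic degree} $d_\ell\in\ZZ_\ell$ if the image of $z$ is $d_\ell$ times the image of $z'$ for all $\Delta$ and $k$. If this holds for all primes $\ell$, then $\varphi$ has {\it degree} $d=(d_\ell)\in\hat\ZZ$. For profinite maps between tori every element of $\hat\ZZ$ occurs as a degree.

\begin{theorem}\label{main}
Let $M$ be a hyperbolic $n$-manifold with torus cusps, $X$ any cycle, and $X\to M$ a profinite map of degree $d\in\hat\ZZ$. Then $d$ is an ordinary integer, and $X$ has a representation $\rho$ over $\bqq$ such that
$$
\g(\rho,z)=d\cdot\g(M),\qquad r(\g(\rho,z))=d\cdot\vo(M).
$$
If the map is only known to have an $\ell$-adic degree $d$ for one prime $\ell$, then $d$ is rational and such a representation still exists.
\end{theorem}

The identity map of $M$ corresponds to theorem \ref{gon}.

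\vskip 3mm\noindent
{\bf 3. The other regulators}.
Let $\|z\|$ be Gromov's $\ell^1$-seminorm. By the theorem of Gromov and Thurston, the fundamental class of $M$ has seminorm $\vo(M)/v_n$, where $v_n$ is the volume of the regular ideal simplex.

\begin{theorem}\label{bound}
For all $N$ and $n$ the Borel class in $H^n(GL_N(\CC);\RR)$ is represented by a bounded cocycle. There is a constant $C_n$ such that
$$
|r(\g(\rho,z))|\le C_n\|z\|
$$
for every cycle and every representation. In particular:

a) $|r(\sigma\g(M))|\le C_nv_n^{-1}\vo(M)$ for every hyperbolic $n$-manifold $M$ and every $\sigma\in{\rm Gal}(\bqq/\QQ)$.

b) In theorem \ref{main} one has $|d|\cdot\vo(M)\le C_n\|z\|$. For $n=3$ this holds with the optimal constant $v_3$.
\end{theorem}

So a closed manifold with a profinite map of nonzero degree to a closed hyperbolic $n$-manifold has positive simplicial volume.

\vskip 3mm\noindent
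{\bf 4. Manifolds with the same finite quotients}.

\begin{theorem}\label{three}
Let $M,M'$ be hyperbolic $3$-manifolds. Every isomorphism between the profinite completions of their fundamental groups has degree $\pm1$. If the orientations are chosen so that the degree is $1$, then
$$
\g(M)=\g(M'),\qquad \vo(M)=\vo(M').
$$
If the manifolds are closed, their fundamental classes coincide already in $H_3(PSL_2(\CC);\ZZ)$.
\end{theorem}

The last assertion implies that the Chern--Simons invariants agree modulo $\pi^2$, in the normalization of [N].

Call $M$ {\it good} if $\pi_1M$ and its profinite completion have the same cohomology with all finite coefficients, and the closure of each cusp group is its profinite completion. Hyperbolic $3$-manifolds are good by the work of Agol and Wise (see [AFW]). So are compact arithmetic manifolds of simplest type in any dimension [BHW]. An isomorphism of completions {\it respects the cusps} if it matches the closures of the cusp groups bijectively, up to conjugacy.

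\begin{theorem}\label{high}
Let $M,M'$ be good hyperbolic manifolds of dimension $n\ge5$, with an isomorphism of profinite completions which respects the cusps.

a) If the cusps are tori, the isomorphism has degree $\pm1$. If the degree is $1$, then $\Xi(M)=\Xi(M')$.

b) $\vo(M')\le C_nv_n^{-1}\vo(M)$. For a given $M$ there are only finitely many such $M'$ up to isometry.
\end{theorem}

For $n\ge5$ we do not prove that $\g(M)=\g(M')$. By part a) this would follow from a positive answer to the next question.

\begin{problem}
Is $\g(M)$ the only point of $\Xi(M)$ at which $r$ is maximal?
\end{problem}

\noindent
{\bf 5. Earlier work}.
The closest predecessor is Liu's paper [L2]. He compared the algebraic representations of two closed hyperbolic $3$-manifolds with the same finite quotients, and deduced that the volumes are equal {\it assuming the conjectural injectivity of $p$-adic Borel regulators}. The idea of studying finite quotients through $K$-theory classes is his. We avoid that conjecture by fixing $\ell$ and localizing at the infinitely many primes not dividing $\ell$. This use of Kummer theory and Chebotarev's theorem comes from the ``support problem'', see [BGK] and also [CGZ]. The finiteness assertion of theorem \ref{high} was proved for $n=3$ in [L1], by means of fibrations over the circle.

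For $n=3$, theorem \ref{bound}a) with constant $1$ is due to Neumann and Yang [NY]. Boundedness of the Borel classes is a case of a question of Dupont [Du1]. For $m=2,3$ it follows from the formulas in terms of the dilogarithm and trilogarithm [G4], and for $m=2$ the exact norm is known [BBI]. Our proof combines Goncharov's Grassmannian polylogarithm [G3] with an identity from the theory of amoebas [PR], [MN].

\vskip 3mm\noindent
{\bf 6. The structure of the paper}.
Chapter 2 attaches Galois cohomology classes to a representation. Chapter 3 proves a local-global principle for them, and with it theorem \ref{main}. Chapter 4 proves theorem \ref{bound}, and chapter 5 proves theorems \ref{three} and \ref{high}.

\section{\'Etale regulators of a representation}

{\bf 1. The class $\g(\rho,z)$}.
We use three split groups $G$, each with a virtual representation $V=V_1-V_2$ and an integer $e$:
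$$
\begin{array}{lll}
G=SO_{2m}, & V={\rm Sym}^2S_+-\Lambda^2S_+, & e=2^m;\\
G=SL_2\ (m=2), & V=\mbox{the standard representation}, & e=1;\\
G=PGL_2\ (m=2), & V=\mbox{the adjoint representation}, & e=4.
\end{array}
$$
Here $S_+$ is a half-spin representation. In the last two cases $U$ is the upper unipotent subgroup. In all cases $U$ is a vector group, and some $t\in G(\ZZ[1/2])$ acts on it by conjugation as multiplication by $4$.

Let $F$ be a field of characteristic zero. Conjugation by $t$ acts trivially on $H_j(G(F);\QQ)$, and by $4^j$ on $H_j(U(F);\QQ)=\Lambda^j_\QQ U(F)$. The exact sequence of the pair therefore gives
\begin{equation}\label{split}
H_n(G(F),U(F);\QQ)=H_n(G(F);\QQ)\oplus W,
\end{equation}
where $t$ acts on $W$ by $4^{n-1}$. The quotient of $H_n(GL(F);\QQ)$ by the decomposable classes is $K_n(F)_\QQ$. For a relative class $x$, project it to the first summand of (\ref{split}), apply $e^{-1}(V_{1*}-V_{2*})$, and pass to this quotient. The result is $\g(x)\in K_n(F)_\QQ$. We put $\g(\rho,z)=\g(\rho_*z)$.

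By Weil's rigidity theorem the holonomy of $M$ is conjugate to a representation over $\bqq$. Its class is the element $\g(M)$ of [G1]. Indeed, Goncharov lifts the relative class to an absolute one after enlarging $U$ by its dilations, and this kills $W$. He then applies $S_+$. The weights of $V$ are twice those of $S_+$, so the Borel class pulled back by $V$ is $2^m$ times the one pulled back by $S_+$. Thus the two elements have the same regulators at all embeddings, and they are equal by Borel's theorem [Bo]. For the same reason the three groups give the same element when $m=2$.

\vskip 3mm\noindent
{\bf 2. Galois cohomology classes}.
Fix a prime $\ell$ and regard $BG$ as a simplicial scheme over $\ZZ[1/2\ell]$. Let $s_m$ be the $m$-th Newton polynomial in the \'etale Chern classes, and set
$$
\kappa=s_m(V_1)-s_m(V_2)\in H^{2m}(BG,\ZZ/\ell^k(m)).
$$
For $SL_2$ take instead $\kappa=c_2(V)$, so that $2\kappa=-s_2(V)$. The terms of $BU$ are affine spaces, so $BU$ has the cohomology of the base. The class $\kappa$ vanishes at the base point. Hence it has a unique lift to the pair $(BG,BU)$, and the lift is invariant under $t$.

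For a $\ZZ[1/2\ell]$-algebra $A$, pull $\kappa$ back by the evaluation map ${\rm Spec}\,A\times BG(A)\to BG$ and take the slant product. We obtain homomorphisms
\begin{equation}\label{slant}
H_n(G(A),U(A);\ZZ/\ell^k)\longrightarrow H^1({\rm Spec}\,A,\ZZ/\ell^k(m)),
\end{equation}
natural in $A$ and compatible as $k$ varies. So an integral class $x$ has an image
$$
c_\ell(x)\in H^1(A,\ZZ_\ell(m)):=\varprojlim_kH^1({\rm Spec}\,A,\ZZ/\ell^k(m)).
$$
For a noetherian domain $A$ this is the continuous cohomology of the \'etale fundamental group. We write $c_\ell(\rho,z)=c_\ell(\rho_*z)$.

\begin{lemma}\label{soule}
For a number field $F$ there is an injective $\QQ_\ell$-linear map
$K_n(F)\otimes\QQ_\ell\to H^1(F,\ZZ_\ell(m))\otimes\QQ$
which sends $\g(x)$ to $c_\ell(x)$ for all $x$.
\end{lemma}

{\bf Proof}. Since $c_\ell$ is invariant under $t$, it vanishes on $W$. On the first summand of (\ref{split}) it is a nonzero multiple of $V_{1*}-V_{2*}$ followed by the slant product with $s_m$ on $H_n(GL(F))$. The class $s_m$ is additive in direct sums, so this slant product kills decomposable classes. On $K_n(F)$ it is $\pm m$ times Soul\'e's Chern class map. For $m\ge2$ the latter becomes injective after tensoring with $\QQ_\ell$ ([S], see also [We], ch.~VI). The lemma is proved.

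\vskip 3mm\noindent
{\bf 3. Rigidity}.
The following is an \'etale form of the classical rigidity of regulators.

\begin{lemma}\label{rigid}
Given a cycle $X$, over every sufficiently large number field $F$ there are finitely many representations $\rho_j$ with the following property. For every field $E\supset F$ and every representation $\rho$ over $E$ there is an index $j$ such that
$$
c_\ell(\rho,z)=c_\ell(\rho_j,z)|_E\qquad\mbox{for all }\ell .
$$
\end{lemma}

{\bf Proof}. The groups $\pi$ and $\pi_i$ are finitely generated, so the data $(\rho,(g_i))$ are the points of an affine scheme of finite type over $\QQ$. Over $\bqq$, partition it into finitely many smooth connected affine varieties $R_j$. Choose $F$ so that each $R_j$ is defined over $F$ and has an $F$-point $\rho_j$.

The universal representation over $R_j$ gives a class in $H^1(R_j,\ZZ_\ell(m))$. There is an exact sequence
$$
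0\to H^1(F,\ZZ_\ell(m))\to H^1(R_j,\ZZ_\ell(m))\to
H^1(R_{j,\bqq},\ZZ_\ell(m))^{{\rm Gal}(\bqq/F)} .
$$
The group $H^1(R_{j,\bqq},\ZZ_\ell)$ is torsion free, and its Frobenius weights are at most $2$ [De]. After the twist they are at most $2-2m<0$. So the last term vanishes, and the universal class comes from $F$. Restriction to the point $\rho_j$ identifies it with $c_\ell(\rho_j,z)$. Every representation over $E$ is an $E$-point of some $R_j$, and the lemma follows.

\vskip 2mm
Lemmas \ref{soule} and \ref{rigid}, applied to finite extensions of $F$, show that $\Xi(X)$ consists of the finitely many elements $\g(\rho_j,z)$.

\section{A local-global principle}

{\bf 1. A lemma on Galois cohomology}.
For a prime $\p$ of a number field $F$, denote by $F_\p$ the completion and by ${\cal O}_\p$ its ring of integers.

\begin{lemma}\label{cheb}
Let $J$ be a finite set, $L$ a set of primes, and $f_{j,\ell}\in H^1(F,\ZZ_\ell(m))$ for $j\in J$, $\ell\in L$. Suppose that for almost every $\p$ there is $j(\p)\in J$ such that $f_{j(\p),\ell}$ vanishes over $F_\p$ for all $\ell\in L$ prime to $\p$. Then there is $j$ such that $f_{j,\ell}=0$ for all $\ell\in L$.
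\end{lemma}

{\bf Proof}. Call $j$ {\it bad} if some $f_{j,\ell}$ has infinite order. For each bad $j$ choose such a prime $\ell_j$ and a continuous cocycle $f_j$ representing $f_{j,\ell_j}$. Let $\chi_j$ be the $m$-th power of the $\ell_j$-adic cyclotomic character, and let $H\subset{\rm Gal}(\bqq/F)$ be the intersection of the kernels of the $\chi_j$.

The restriction of $f_j$ to $H$ is a homomorphism to $\ZZ_{\ell_j}$. It is not zero. Otherwise $f_j$ would factor through the abelian group ${\rm Gal}(\bqq/F)/H$, and then
$$
(\chi_j(g)-1)f_j(g')=(\chi_j(g')-1)f_j(g)
$$
for all $g,g'$. Taking $g$ with $\chi_j(g)\ne1$, we would find that the class of $f_j$ has finite order.

The kernel of $f_j|_H$ is thus a closed subgroup of infinite index, and has Haar measure zero. So there are $h\in H$ and $k\ge1$ such that $f_j(h)\not\equiv0\pmod{\ell_j^k}$ for all bad $j$.

The pairs $(\chi_j,f_j)$ modulo $\ell_j^k$ define a homomorphism from ${\rm Gal}(\bqq/F)$ to a finite product of affine groups. By Chebotarev's theorem, for infinitely many $\p$ some decomposition group at $\p$ contains an element $g$ with the same image as $h$. For each bad $j$ we have
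$$
\chi_j(g)\equiv1,\qquad f_j(g)\not\equiv0\pmod{\ell_j^k}.
$$
A coboundary takes at $g$ a value divisible by $\chi_j(g)-1$. Hence $f_j$ is not a coboundary over $F_\p$. It follows that $j(\p)$ is not bad for almost all of these primes.

Some index $j$ which is not bad therefore equals $j(\p)$ for infinitely many $\p$. Fix $\ell\in L$ and choose such a $\p$ prime to $\ell$. For $E=F$ and $E=F_\p$ we have $H^0(E,\QQ_\ell(m))=0$, so the torsion subgroup of $H^1(E,\ZZ_\ell(m))$ is $H^0(E,\QQ_\ell/\ZZ_\ell(m))$. Thus restriction to $F_\p$ is injective on torsion. Since $f_{j,\ell}$ is torsion and vanishes over $F_\p$, it is zero. The lemma is proved.

\vskip 3mm\noindent
{\bf 2. Pulling a class back by a profinite map}.

\begin{theorem}\label{lg}
Let $\varphi:X\to X'$ be a profinite map of cycles which has $\ell$-adic degree $d_\ell$ for each $\ell$ in a set of primes $L$. For every representation $\rho'$ of $X'$ over $\bqq$ there is a representation $\rho$ of $X$ such that, over a number field where both are defined,
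$$
c_\ell(\rho,z)=d_\ell\cdot c_\ell(\rho',z')\qquad\mbox{for all }\ell\in L.
$$
\end{theorem}

{\bf Proof}. Choose $F$ and the $\rho_j$ as in lemma \ref{rigid}, with $F$ so large that $\rho'$ and its elements $g'_a$ are defined over ${\cal O}_F[1/N]$ for some even $N$. Let $\p$ be prime to $N$. The group $G({\cal O}_\p)$ is profinite, so $\rho'$ extends to a continuous homomorphism $\hat\rho'_\p:\hat\pi'\to G({\cal O}_\p)$. Put
$$
\rho_\p=\hat\rho'_\p\circ\varphi,\qquad g_i=\hat\rho'_\p(u_i)\,g'_{a(i)}.
$$
Since $U({\cal O}_\p)$ is closed, this is a representation of $X$ over ${\cal O}_\p$.

Let ${\mathbb F}$ be the residue field and let $\ell\in L$ be prime to $\p$. The reduction of $\rho'$ factors through a finite quotient $\Delta$. It maps the group (\ref{fin}) to $H_n(G({\mathbb F}),U({\mathbb F});\ZZ/\ell^k)$. By the definition of degree, the reduction of $\rho_{\p*}z$ equals $d_\ell$ times the reduction of $\rho'_*z'$ in this group. The ring ${\cal O}_\p$ is henselian, so
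$$
H^1({\cal O}_\p,\ZZ/\ell^k(m))=H^1({\mathbb F},\ZZ/\ell^k(m)).
$$
Naturality of (\ref{slant}) now gives $c_\ell(\rho_\p,z)=d_\ell\,c_\ell(\rho',z')$ over ${\cal O}_\p$, and hence over $F_\p$.

Apply lemma \ref{rigid} to $\rho_\p$ and $E=F_\p$. It provides an index $j(\p)$, independent of $\ell$, with $c_\ell(\rho_\p,z)=c_\ell(\rho_{j(\p)},z)|_{F_\p}$. Therefore the classes
$$
f_{j,\ell}=c_\ell(\rho_j,z)-d_\ell\,c_\ell(\rho',z')
$$
satisfy the hypothesis of lemma \ref{cheb}, and one of the $\rho_j$ is the required representation. The theorem is proved.

\vskip 3mm\noindent
{\bf 3. Proof of theorem \ref{main}}.
Take for $\rho'$ the holonomy of $M$. By theorem \ref{lg} and lemma \ref{soule},
$$
\g(\rho,z)=d_\ell\cdot\g(M)\quad\mbox{in }K_n(F)\otimes\QQ_\ell,\qquad \ell\in L.
$$
Both $\g(\rho,z)$ and $\g(M)$ lie in $K_n(F)_\QQ$, and $\g(M)\ne0$ by theorem \ref{gon}. Apply a $\QQ$-linear functional which takes the value $1$ on $\g(M)$. We find that $d_\ell$ is a rational number $d$ independent of $\ell$, and $\g(\rho,z)=d\,\g(M)$. If $L$ contains all primes, then $d$ lies in every $\ZZ_\ell$ and so is an integer. Theorem \ref{main} is proved, for each of the three groups $G$.

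\section{The Borel classes are bounded}

{\bf 1. The Grassmannian polylogarithm}.
Let $l_0,\dots,l_n$ be $2m$ linear forms on $\CC^m$ in general position, and put $f_i=l_i/l_0$. Up to a constant factor, Goncharov's Grassmannian polylogarithm is
\begin{equation}\label{grass}
{\cal L}(l_0,\dots,l_n)=\int_{\CC P^{m-1}}\log|f_1|\;d\log|f_2|\wedge\dots\wedge d\log|f_n| .
\end{equation}
The integral converges absolutely. Indeed, the hyperplanes form a divisor with normal crossings. If its local equation is $y_1\cdots y_s=0$, the integrand is $O\bigl((1+\sum|\log|y_i||)/|y_1\cdots y_s|\bigr)$.

\begin{proposition}\label{amoeba}
The function ${\cal L}$ is bounded by a constant depending only on $m$.
\end{proposition}

{\bf Proof}. The $f_i$ are affine functions on $\CC^{m-1}=\{l_0\ne0\}$. Let $\Omega\subset\CC^{m-1}$ be the set where none of them vanishes. Its real dimension is $n-1$. We claim that for each $j$
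\begin{equation}\label{area}
\int_\Omega\Bigl|\bigwedge_{i\ne j}d\log|f_i|\Bigr|
=\int_\Omega\Bigl|\bigwedge_{i\ne j}d\arg f_i\Bigr|\le\pi^{n-1}.
\end{equation}
By the Cauchy--Riemann equations, multiplication by $\sqrt{-1}$ on the tangent space carries $d\log|f_i|$ to $\pm d\arg f_i$. It has determinant $1$, which gives the equality.

For the inequality consider the map $(\arg f_i)_{i\ne j}:\Omega\to(\RR/\pi\ZZ)^{n-1}$. Fixing $\arg f_i$ modulo $\pi$ is a real affine condition on $\CC^{m-1}$. At a regular point these $n-1$ conditions are independent, so they have a single solution. Thus the map is injective on its set of regular points, and (\ref{area}) follows.

The map $\lambda=(\log|f_1|,\dots,\log|f_n|):\Omega\to\RR^n$ is proper. So $\lambda_*[\Omega]$ is a locally finite integral cycle of codimension one in $\RR^n$. It is the boundary of an integer-valued function $w$, the winding number, which is defined up to an additive constant. This means that
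\begin{equation}\label{stokes}
\int_\Omega\lambda^*\alpha=\int_{\RR^n}w\,d\alpha
\end{equation}
for all compactly supported smooth $(n-1)$-forms $\alpha$. By (\ref{area}), each derivative $\partial w/\partial x_j$ is a measure of total mass at most $\pi^{n-1}$.

We now use the Sobolev inequality for functions of finite total variation ([AFP], theorem 3.47). It gives a constant $b$ such that the norm of $w-b$ in $L^{n/(n-1)}(\RR^n)$ is bounded in terms of $n$. Since $w$ takes integer values, $b$ is an integer, and we may assume $b=0$. Integrality also gives
$$
\int|w|\le\int|w|^{n/(n-1)}\le C(n).
$$

Finally, take a compactly supported smooth function $\psi$ equal to $1$ near the origin. Apply (\ref{stokes}) to $\alpha=\psi(x/R)\,x_1\,dx_2\wedge\dots\wedge dx_n$ and let $R\to\infty$. The coefficient of $d\alpha$ is uniformly bounded and tends to $1$ pointwise. By dominated convergence on both sides, ${\cal L}=\int w$. The proposition is proved.

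\vskip 3mm\noindent
{\bf 2. The Borel class}.
We recall Goncharov's formula ([G2]; [G3], ch.~5). Let $N\ge m$, and let $F_0,\dots,F_n$ be complete flags in $\CC^N$ in general position. For nonnegative integers with $k_0+\dots+k_n=N-m$, the quotient $\CC^N/\sum_iF_i^{k_i}$ has dimension $m$. The subspaces $F_i^{k_i+1}$ project to $2m$ lines in it, which we regard as linear forms on the dual space, defined up to scalars. The function ${\cal L}$ does not depend on these scalars. Let ${\cal L}_N(F_0,\dots,F_n)$ be the sum of its values over all $(k_0,\dots,k_n)$.

The result we use is that ${\cal L}_N$ is an invariant cocycle representing a nonzero multiple of the Borel class. (For $N=m$ this is proved in [G3]. The classes are compatible with increasing $N$, and restriction from $GL_N(\CC)$ to $GL_m(\CC)$ is injective on continuous cohomology of degree $2m-1$.) To evaluate it on a simplicial cycle with a flat bundle, one chooses generic flags at the vertices and sums over the simplices.

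By proposition \ref{amoeba}, ${\cal L}_N$ is bounded. After one barycentric subdivision, each simplex of a given cycle has distinct vertices, so generic flags can be chosen. The subdivision multiplies the $\ell^1$-norm by at most $(n+1)!$. Hence the Borel class is a bounded functional for the $\ell^1$-seminorm on $H_n(GL_N(\CC);\RR)$. By the Hahn--Banach theorem it is represented by a bounded cocycle.

\vskip 3mm\noindent
{\bf 3. End of the proof of theorem \ref{bound}}.
Pulling back by $V_1$ and $V_2$, we see that $r\circ\g$ is given on $H_n(G(\bqq);\QQ)$ by a bounded class. The group $P$ generated by $U(\bqq)$ and $t$ is solvable, so its bounded cohomology vanishes in positive degrees [Gr]. Our class therefore lifts to a bounded class of the pair $(G(\bqq),P)$.

The restriction of this lift to $(G(\bqq),U(\bqq))$ is invariant under $t$, so it vanishes on $W$. By (\ref{split}) it equals $r\circ\g$ on the whole relative homology group. Maps of pairs do not increase the seminorm, and we get $|r(\g(\rho,z))|\le C_n\|z\|$.

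For a), pass to a finite cover with torus cusps, which multiplies both sides by its degree. Then apply the inequality to the conjugate of the holonomy by $\sigma$. Part b) follows from theorem \ref{main}.

For $n=3$ take $G=PGL_2$. The signed volume of the ideal tetrahedron
\begin{equation}\label{tet}
(g_0\infty,\ g_1\infty,\ g_2\infty,\ g_3\infty)
\end{equation}
is a cocycle representing the Borel class. It is bounded by $v_3$ and vanishes on $P$. So it computes $r\circ\g$, and $|d|\vo(M)\le v_3\|z\|$. Equality holds for the identity map of $M$. Theorem \ref{bound} is proved.

\section{Proof of theorems \ref{three} and \ref{high}}

{\bf 1. The degree of an isomorphism}.
Let $M$ be good, with torus cusps. By the five lemma, the inverse limit over $\Delta$ of the groups (\ref{fin}) is $H_n(M,\partial M;\ZZ/\ell^k)=\ZZ/\ell^k$, generated by the fundamental class. So an isomorphism between the completions for two such manifolds which respects the cusps has a degree $d\in\hat\ZZ^*$. It defines profinite maps in both directions. By theorem \ref{main}, $d$ is an integer. Hence $d=\pm1$, and we choose the orientations so that $d=1$.

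\vskip 3mm\noindent
{\bf 2. Proof of theorem \ref{high}}.
Apply theorem \ref{lg} and lemma \ref{soule} to an arbitrary representation of $M'$. This gives $\Xi(M')\subset\Xi(M)$. By symmetry the two sets are equal, which proves a).

For b), choose a finite cover of $M$ with torus cusps. The corresponding cover of $M'$ has the same degree. Its cusp groups are abelian, so its cusps are tori too. Both covers are good. Theorem \ref{bound}b), applied to the profinite map between them, gives $\vo(M')\le C_nv_n^{-1}\vo(M)$. By Wang's theorem [Wa], in each dimension at least $4$ there are only finitely many hyperbolic manifolds of bounded volume. Theorem \ref{high} is proved.

\vskip 3mm\noindent
{\bf 3. Dimension three}.
We need two known facts.

i) In the completion of a hyperbolic $3$-manifold group, the closures of the cusp groups form a malnormal family, and their conjugates are the maximal closed subgroups isomorphic to $\hat\ZZ^2$ ([WZ1], [WZ2]). So every isomorphism respects the cusps, and s.~5.1 applies.

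ii) For a representation $\rho$ of a hyperbolic $3$-manifold $M'$ in $PSL_2(\CC)$, the value of the cocycle (\ref{tet}) on $\rho_*[M']$ is the volume $\vo(\rho)$ of the representation. It does not depend on the elements $g_i$. One has $\vo(\rho)\le\vo(M')$, with equality only if $\rho$ is conjugate to the holonomy ([Dn], [F]).

Theorem \ref{main} for $G=PGL_2$ gives a representation $\rho$ of $M'$ with $\g(\rho,[M'])=\g(M)$. By ii),
$$
\vo(M)=\vo(\rho)\le\vo(M').
$$
Exchanging $M$ and $M'$ shows that the volumes are equal. Therefore $\rho$ is conjugate to the holonomy of $M'$. All Galois conjugates of these two representations then have equal volumes, so $\g(\rho,[M'])=\g(M')$ by Borel's theorem. Thus $\g(M)=\g(M')$.

\vskip 3mm\noindent
{\bf 4. The integral class}.
Let $M$ and $M'$ be closed. Take $G=SL_2$ and a lift $\rho_0$ of the holonomy of $M$ to $SL_2(\bqq)$. Theorem \ref{lg} gives a representation $\rho$ of $M'$ such that the class
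$$
x=\rho_*[M']-\rho_{0*}[M]
$$
has $c_\ell(x)=0$ for all $\ell$. In particular $\g(x)=0$, and by s.~5.3 the representation $\rho$ is conjugate to a lift of the holonomy of $M'$. It remains to prove that $x=0$ in $H_3(SL_2(\bqq);\ZZ)$.

By the theorems of Bloch--Wigner and Suslin (see [Du2], ch.~8), the kernel of $\g$ on this group is its torsion subgroup, and it is the image of $H_3$ of the diagonal group of roots of unity. So over a large number field $F$ the class $x$ is the image of some $y\in H_3(\mu_q;\ZZ)$.

The reduced cohomology of ${\rm Spec}\,F\times B\mu_q$ is killed by $q$. Hence the pullback of $\kappa=c_2$ to it is the Bockstein image of a class $\hat\kappa$ of degree $3$ with coefficients in $\QQ_\ell/\ZZ_\ell(2)$. Up to sign, $c_\ell(x)$ is the image of $\langle\hat\kappa,y\rangle$ under the injection
$$
H^0(F,\QQ_\ell/\ZZ_\ell(2))\longrightarrow H^1(F,\ZZ_\ell(2)).
$$
So $\langle\hat\kappa,y\rangle=0$.

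This pairing can be computed over $\bqq$. There the standard representation restricts to $\theta\oplus\theta^{-1}$, where $\theta$ is a faithful character of $\mu_q$. Thus $c_2=-c_1(\theta)^2$ generates $H^4(\mu_q,\ZZ_\ell(2))$, and pairing with $\hat\kappa$ is injective on the $\ell$-primary part of $H_3(\mu_q;\ZZ)$. Since $\ell$ is arbitrary, $y=0$. Theorem \ref{three} is proved.

\vskip 5mm\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[AFP]}] Ambrosio L., Fusco N., Pallara D.: {\it Functions of bounded variation and free discontinuity problems}, Oxford, 2000.
\item[{[AFW]}] Aschenbrenner M., Friedl S., Wilton H.: {\it 3-manifold groups}, EMS, 2015.
\item[{[BGK]}] Banaszak G., Gajda W., Kraso\'n P.: {\it A support problem for $K$-groups of number fields}, C. R. Acad. Sci. Paris 331 (2000).
\item[{[BHW]}] Bergeron N., Haglund F., Wise D.: {\it Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).
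\item[{[Bo]}] Borel A.: {\it Cohomologie de $SL_n$ et valeurs de fonctions z\^eta aux points entiers}, Ann. Scuola Norm. Sup. Pisa 4 (1977).
\item[{[BBI]}] Bucher M., Burger M., Iozzi A.: {\it The bounded Borel class and 3-manifold groups}, Duke Math. J. 167 (2018).
\item[{[CGZ]}] Calegari F., Garoufalidis S., Zagier D.: {\it Bloch groups, algebraic $K$-theory, units, and Nahm's conjecture}, Ann. Sci. \'ENS 56 (2023).
\item[{[De]}] Deligne P.: {\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\item[{[Dn]}] Dunfield N.: {\it Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).
\item[{[Du1]}] Dupont J.: {\it Bounds for characteristic numbers of flat bundles}, Lecture Notes in Math. 763 (1979).
\item[{[Du2]}] Dupont J.: {\it Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.
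\item[{[F]}] Francaviglia S.: {\it Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004).
\item[{[G1]}] Goncharov A.B.: {\it Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. 12 (1999); alg-geom/9601021.
\item[{[G2]}] Goncharov A.B.: {\it Explicit construction of characteristic classes}, Adv. Soviet Math. 16 (1993).
\item[{[G3]}] Goncharov A.B.: {\it Polylogarithms, regulators, and Arakelov motivic complexes}, J. Amer. Math. Soc. 18 (2005).
\item[{[G4]}] Goncharov A.B.: {\it Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).
\item[{[Gr]}] Gromov M.: {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\item[{[L1]}] Liu Y.: {\it Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups}, Invent. Math. 231 (2023).
\item[{[L2]}] Liu Y.: {\it Finite quotients, arithmetic invariants, and hyperbolic volume}, arXiv:2105.01022.
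\item[{[MN]}] Madani F., Nisse M.: {\it On the volume of complex amoebas}, Proc. Amer. Math. Soc. 141 (2013).
\item[{[N]}] Neumann W.: {\it Realizing arithmetic invariants of hyperbolic 3-manifolds}, arXiv:1108.0062.
\item[{[NY]}] Neumann W., Yang J.: {\it Bloch invariants of hyperbolic 3-manifolds}, Duke Math. J. 96 (1999).
\item[{[PR]}] Passare M., Rullg{\aa}rd H.: {\it Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004).
\item[{[S]}] Soul\'e C.: {\it On higher $p$-adic regulators}, Lecture Notes in Math. 854 (1981).
\item[{[Wa]}] Wang H.C.: {\it Topics on totally discontinuous groups}, in Symmetric spaces, Dekker, 1972.
\item[{[We]}] Weibel C.: {\it The $K$-book}, Amer. Math. Soc., 2013.
\item[{[WZ1]}] Wilton H., Zalesskii P.: {\it Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017).
\item[{[WZ2]}] Wilton H., Zalesskii P.: {\it Profinite detection of 3-manifold decompositions}, Compos. Math. 155 (2019).
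\end{itemize}
\end{document}
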